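\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem*{corollary*}{Corollary}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbf E}
\def\Q{\mathbf Q}
\def\ii{\mathrm i}

\title{From thermal noise to a random hydrodynamic limit:\\
Spontaneous stochasticity in a multi-lane exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a lattice gas in which thermal fluctuations reach the largest spatial scale in finite macroscopic time. It is a four-lane exclusion process with fixed, positive, finite range rates and Bernoulli equilibria.

We observe density profiles of amplitude $N^{-\beta}$ on $N$ sites at times of order $N^{1+\beta}$, with $\beta<1/2$ close to $1/2$. For a class of multi-lane models we first derive the resonant wave equations of Majda and Rosales, for all times. In the four-lane model, Lipschitz profiles obey a law of large numbers. But for every $\alpha<1$ there are rates and a $C^\alpha$ profile, stationary for the limiting equations, such that \emph{every limit point of the density field is random on every interval $[0,t]$}. No shocks are involved.
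\end{abstract}

\section{Introduction}

In \cite{BMEG}, Bandak, Mailybaev, Eyink and Goldenfeld argue that molecular noise is enough to randomize all scales of a rough flow in a finite time, which does not grow as the noise tends to zero. This is called Eulerian spontaneous stochasticity. The proposed mechanism is the inverse cascade of errors of Lorenz \cite{Lo}, started by the thermal fluctuations considered by Ruelle \cite{Ru}. The evidence in \cite{BMEG} consists of estimates and shell model simulations. For the theory of hydrodynamic limits the question is this: can a conservative particle system, started in local equilibrium with a deterministic continuous profile, have a random macroscopic evolution without forming shocks? The rigorous examples of spontaneous stochasticity that we found in the literature concern differential equations or multiscale maps to which noise is added, see \cite{EB,MR,MM}. In the particle system of De Masi, Presutti and Vares \cite{DPV}, fluctuations at an unstable state become macroscopic, but only after a diverging macroscopic time.

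We answer the question affirmatively, in the incompressible type scaling of \cite{EMY,Se,TV}. For one conservation law the limit in that scaling is the Burgers equation. For two conservation laws, Valk\'o \cite{Va} and Xu and Zhao \cite{XZ} obtain two decoupled Burgers equations, as long as the solutions are smooth. All these limits are deterministic. With three or more conservation laws waves can resonate, and this case is stated as open in \cite{XZ}. We treat it for a class of models whose quadratic interactions couple three different waves. We then choose four wave speeds so that the resonances form an infinite chain of scales, and prove that thermal noise travels down the whole chain.

The result has limits. The model is designed for the purpose, and nothing is claimed about the Navier--Stokes equations. We need $\beta$ close to $1/2$. We show that all limit points are random, but not that there is only one.

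The proof has two parts. The first gives closed equations for the Fourier modes, with an error \emph{smaller than the thermal fluctuations}. It uses no stability of the limiting equations. As in \cite[Section 4.3]{TV}, an equilibrium Feynman--Kac bound is transferred to the perturbed process at an entropy cost $O(N^{1-2\beta})$. We combine this with flows, as in Jara and Menezes \cite{JM}, and with a bilinear corrector of the type of Glimm's interaction functional. A related removal of products of waves with different speeds appears, for equilibrium fluctuations, in \cite{CGMO}. The second part analyses the chain of scales. Designing quadratic interactions to pass a signal between scales is an idea of Tao \cite{Ta}. Our difficulty is that the small scales are out of control once they have been excited, and might cancel their own signal. We show that the first pulse of each scale outweighs everything it does later (Lemma \ref{transfer}).

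Section \ref{prelim} introduces the models and the formal limit. The results are stated in Section \ref{result} and proved in Section \ref{proof}.

\section{Preliminaries}\label{prelim}

\subsection{The models}

\subsubsection{State space and rates}

Let $\T=\R/\Z$ and $\T_N=\Z/N\Z$. There are finitely many lanes, labelled by $i,j,l\in\{1,\dots,I\}$. A configuration is a family of spins $\sigma^i_x\in\{-1,1\}$, $x\in\T_N$, where $1$ stands for a particle and $-1$ for a hole.

Fix distinct integers $\lambda_i$ and a real symmetric tensor $g_{ijl}$ which vanishes unless $i,j,l$ are all different. For $0\le s\le1$ write $\sigma^i_{x+s}=(1-s)\sigma^i_x+s\sigma^i_{x+1}$, and set
\[
h^i_x=\frac{\lambda_i}2(\sigma^i_{x-1}+\sigma^i_{x+2})
+\sum_{j<l}g_{ijl}\int_0^1\sigma^j_{x+s}\sigma^l_{x+s}\,ds .
\]
Fix a constant $D>\max|h^i_x|$. For a bond $\mathfrak b=(i,x)$, let $\sigma^{\mathfrak b}$ be the configuration with $\sigma^i_x$ and $\sigma^i_{x+1}$ exchanged. The generator is
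\[
LF(\sigma)=\sum_{\mathfrak b=(i,x)}
\Big(D+\tfrac12(\sigma^i_x-\sigma^i_{x+1})h^i_x\Big)
\big(F(\sigma^{\mathfrak b})-F(\sigma)\big).
\]
The rates are positive and do not depend on $N$. The only conserved quantities are the particle numbers of the lanes. These models are variants of the multi-lane processes of \cite{PS}, with the quadratic term discretized as in \cite{SS}.

\subsubsection{The main example}

The \emph{four-lane model} with parameter $\kappa>0$ has
\[
(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=(3,-3,0,1),\qquad
g_{123}=1,\quad g_{124}=\kappa,\quad g_{134}=g_{234}=0 .
\]
Its rates do not change if all spins of lanes 1 and 2 are reversed. We call this the \emph{flip symmetry}.

\subsection{Equilibria and currents}

The function $h^i_x$ does not depend on $\sigma^i_x,\sigma^i_{x+1}$, and
\[
\sum_{i,x}(\sigma^i_x-\sigma^i_{x+1})h^i_x=0 .
\]
Indeed, the terms containing $\lambda_i$ cancel after a shift of $x$. The terms containing $g_{ijl}$ add up to the integral of $-g_{ijl}\partial_s(\sigma^i\sigma^j\sigma^l)$ around the torus. Hence all product measures with a constant density in each lane are stationary.

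We write $\nu$ for the uniform measure and $\|\cdot\|$ for the norm of $L^2(\nu)$. The symmetric part of $L$ exchanges spins at rate $D$. So the Dirichlet form of a probability density $f$ is
\[
\mathcal D(f)=-\int\sqrt f\,L\sqrt f\,d\nu
=\frac D2\sum_{\mathfrak b}\int\Big(\sqrt{f(\sigma^{\mathfrak b})}-\sqrt{f(\sigma)}\Big)^2d\nu .
\]

The current of lane $i$ across $(x,x+1)$ is $D(\sigma^i_x-\sigma^i_{x+1})+(1-\sigma^i_x\sigma^i_{x+1})h^i_x$. Separating its linear part, we get
\begin{equation}\label{Lsigma}
L\sigma^i_x=\sum_{|r|\le2}a_i(r)\sigma^i_{x+r}+w^i_{x-1}-w^i_x,
\qquad \sum_ra_i(r)=0,\quad\sum_rra_i(r)=-\lambda_i,
\end{equation}
where
\begin{equation}\label{w}
w^i_x=\sum_{j<l}g_{ijl}\int_0^1\sigma^j_{x+s}\sigma^l_{x+s}\,ds-\sigma^i_x\sigma^i_{x+1}h^i_x .
\end{equation}
A \emph{monomial} is a product of distinct spins. Monomials are orthonormal in $L^2(\nu)$. The last term of (\ref{w}) consists of monomials of degrees 3 and 4.

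\subsection{The formal limit}

At mean spins $(v_i)$, the expected current of lane $i$ is
\[
(1-v_i^2)\Big(\lambda_iv_i+\sum_{j<l}g_{ijl}v_jv_l\Big).
\]
A small profile in lane $i$ therefore travels with speed $\lambda_i$. At amplitude $N^{-\beta}$, the quadratic terms act on the microscopic time scale $N^{1+\beta}$. Waves of lanes $j,l$ with wave numbers $k-k'$ and $k'$ have a cumulative effect on lane $i$ only if $\lambda_j(k-k')+\lambda_lk'=\lambda_ik$. For the Fourier coefficients in the moving frames, this suggests
\begin{equation}\label{res}
\frac d{dt}u_i(k)=R_i(k,u):=-2\pi\ii k\sum_{j<l}g_{ijl}\,u_j(k-k')\,u_l(k'),
\qquad k'=k\,\frac{\lambda_i-\lambda_j}{\lambda_l-\lambda_j}.
\end{equation}
Here $u_i(-k)=\overline{u_i(k)}$, and coefficients with a non-integer wave number are always read as zero. These are the equations of Majda and Rosales \cite{MaR} for our flux. A \emph{solution} is a family of $C^1$ functions of $t\ge0$ satisfying (\ref{res}).

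In the four-lane model the equations read, for $k\ge1$,
\begin{equation}\label{four}
\begin{aligned}
\dot u_1(k)&=-2\pi\ii k\,\big[u_3(2k)\overline{u_2(k)}+\kappa u_4(3k/2)\overline{u_2(k/2)}\,\big],\\
\dot u_2(k)&=-2\pi\ii k\,\big[u_3(2k)\overline{u_1(k)}+\kappa u_4(3k)\overline{u_1(2k)}\,\big],\\
\dot u_3(2k)&=-4\pi\ii k\,u_1(k)u_2(k),\\
\dot u_4(3k)&=-6\pi\ii k\kappa\,u_1(2k)u_2(k).
\end{aligned}
\end{equation}
The other coefficients with nonnegative wave number are constant. Differentiation shows that the Manley--Rowe quantities
\begin{equation}\label{MRinv}
|u_2(k)|^2+\tfrac12|u_3(2k)|^2+\tfrac13|u_4(3k)|^2,\qquad
|u_1(k)|^2+\tfrac12|u_3(2k)|^2+\tfrac23|u_4(3k/2)|^2
\end{equation}
are conserved for every $k\ge1$.

\section{The main results}\label{result}

\subsection{Initial measures and observables}

Fix $\beta\in(0,1/2)$ and put
\[
m=N^{1-2\beta}.
\]
Let $v^N:\T\to\R^I$ be deterministic continuous profiles converging uniformly to $v$. The process starts from the product measure $\nu^N$ under which $\sigma^i_x$ has mean $N^{-\beta}v^N_i(x/N)$. Expectation for this process is denoted by $\E$. We observe
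\[
u^N_i(k,t)=N^{\beta-1}\sum_{x\in\T_N}\sigma^i_x(N^{1+\beta}t)\,
e^{-2\pi\ii k(x/N-\lambda_iN^\beta t)} .
\]
At time zero the variance of this quantity is at most $1/m$. Thus $u^N_i(k,0)$ converges in probability to the Fourier coefficient $\hat v_i(k)$. Limit points of the law of $u^N$ refer to the product, over $(i,k)$, of the Skorokhod topologies on $[0,\infty)$.

\subsection{What should be expected?}

For $0<\alpha<1$ consider the $C^\alpha$ profile
\[
v^\alpha(x)=\big(0,\,0,\,\mathcal W(2x),\,\mathcal W(3x)\big),\qquad
\mathcal W(x)=-2\sum_{n\ge0}2^{-\alpha n}\sin(2\pi2^nx).
\]
Lanes 1 and 2 are at rest, so this is a stationary solution of (\ref{four}). The modes $u_1(2^n),u_2(2^n)$ are unstable, with a growth rate of order $2^{(1-\alpha)n}$, and lane 4 couples each $n$ to the next. The inverse growth rates are summable. One therefore expects noise from $n=\infty$ to reach every scale, in the sense of the event
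\[
\mathcal A_K=\Big\{\ \max_{t\le K2^{-(1-\alpha)n}}|u_1(2^n,t)|\ge\tfrac12\,2^{-\alpha n}
\quad\text{for all }n\ge0\Big\}.
\]
By the flip symmetry, a deterministic limit would have $u_1\equiv0$. So it is enough to show that $\mathcal A_K$ has positive probability in the limit.

\subsection{Statements}

\begin{theorem}\label{thm1}
Consider any model of Section \ref{prelim}, and fix $T<\infty$. For large $N$ and $1\le|k|\le\sqrt N$,
\begin{equation}\label{closed}
\E\sup_{t\le T}\Big|u^N_i(k,t)-u^N_i(k,0)-\int_0^tR_i(k,u^N(s))\,ds\Big|
\le Ck^2m^3N^{-1/5},
\end{equation}
with $C$ independent of $k$ and $N$. If $7/15<\beta<1/2$, the laws of $u^N$ are tight, and every limit point is concentrated on solutions of (\ref{res}) with initial value $\hat v$.
\end{theorem}

\begin{theorem}\label{thm2}
For every $\alpha\in(0,1)$ there are $\kappa_0>0$ and $\beta_0\in[7/15,1/2)$ with the following property. For the four-lane model with $0<\kappa<\kappa_0$ and $\beta_0<\beta<1/2$, there are $K<\infty$ and $p>0$ such that:
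\begin{enumerate}[(i)]
\item If $v$ is Lipschitz, then (\ref{res}) has a unique solution with initial value $\hat v$. Each $u^N_i(k,\cdot)$ converges to it in probability, uniformly on bounded time intervals.
\item If $v^N=v^\alpha$ for all $N$, then every limit point $\Q$ satisfies $\Q(\mathcal A_K)\ge p$.
\item If $v^N$ is the Fourier partial sum of $v^\alpha$ over $|k|\le2^{J_N+1}$, where $\log\log N\ll J_N\ll\log N$, then every limit point $\Q$ satisfies $\Q(\mathcal A_K)=1$.
\end{enumerate}
\end{theorem}

\begin{corollary*}
In cases (ii) and (iii) the law of large numbers fails along every subsequence and on every initial time interval. More precisely, under every limit point $\Q$ the initial value is deterministic, and
\[
\int_0^t\mathbf{Var}_{\Q}\big(u_1(1,s)\big)\,ds>0\qquad\text{for all }t>0 .
\]
\end{corollary*}

\noindent{\bf Remark.} By (\ref{MRinv}), the random solutions in (ii) and (iii) are lacunary series with coefficients $O(|k|^{-\alpha})$, uniformly in time. So they remain of class $C^\alpha$. Summing (\ref{MRinv}) over $k$ shows that they also conserve the $L^2$ norm.

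\section{Proof}\label{proof}

Subsections \ref{tools}--\ref{eqmodes} prove Theorem \ref{thm1}. Subsection \ref{cascade} is deterministic, and shows that an excited scale excites the next larger one. Subsection \ref{noise} shows that the initial fluctuations start this process. Throughout, $N$ is large.

\subsection{Comparison with equilibrium}\label{tools}

\subsubsection{Two standard facts}

The first fact is Bonami's inequality \cite[Theorem 9.21]{OD}. The second is the Feynman--Kac bound \cite[Appendix 1, Lemma 7.2]{KL}, which does not require reversibility.

\begin{fact}\label{bonami}
If $F$ is a polynomial of degree at most $d$ in the spins and $q\ge2$, then $\|F\|_{L^q(\nu)}\le(q-1)^{d/2}\|F\|$.
\end{fact}

\begin{fact}\label{FK}
Let $V(\tau,\sigma)$ be real and continuous in $\tau$. Suppose that $\int V(\tau,\cdot)f\,d\nu\le\mathcal D(f)$ for all $\tau$ and all probability densities $f$. Then, for the process started from $\nu$,
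\[
\E_\nu\exp\int_0^\tau V(\tau',\sigma(\tau'))\,d\tau'\le1 .
\]
\end{fact}

\subsubsection{Bounds for the perturbed process}

The density $f_0=d\nu^N/d\nu$ satisfies
\begin{equation}\label{renyi}
\|f_0\|^2=\prod_{i,x}\big(1+N^{-2\beta}v_i^N(x/N)^2\big)\le e^{Cm}.
\end{equation}
In particular, the relative entropy of $\nu^N$ with respect to $\nu$ is at most $Cm$. From now on, a function of the configuration at time $t$ is evaluated at $\sigma(N^{1+\beta}t)$.

\begin{lemma}\label{moment}
If $F$ is a polynomial of degree at most $d\le5$, then
$\E\sup_{t\le T}|F|^2\le Cm^d\|F\|^2$.
In particular, $\E\sup_{t\le T}|u^N_i(k,t)|^2\le C$ for all $k$.
\end{lemma}

\begin{proof}
Interpolation between $L^1$ and $L^2$ bounds the $L^{m/(m-1)}(\nu)$ norm of $f_0$ by $\|f_0\|^{2/m}\le C$. By H\"older's inequality,
\[
\E\sup_{t\le T}|F|^2\le C\Big(\E_\nu\sup_{t\le T}|F|^{2m}\Big)^{1/m}.
\]
Bound the last supremum by the initial value plus the sum of the values taken after each jump. The total jump rate is $O(N)$ and $\nu$ is stationary. So the expectation is at most $CN^3\int|F|^{2m}d\nu$. Since $(CN^3)^{1/m}$ is bounded, Fact \ref{bonami} completes the proof.
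\end{proof}

\begin{lemma}\label{odd}
Let $F=\sum_{\mathfrak b}F_{\mathfrak b}$, where each $F_{\mathfrak b}$ is a polynomial of degree at most 5, with coefficients continuous in $t$, and $F_{\mathfrak b}(\sigma^{\mathfrak b})=-F_{\mathfrak b}(\sigma)$. Suppose that $|F|\le N^3$ and $\sum_{\mathfrak b}\|F_{\mathfrak b}\|^2\le\Sigma^2$ at all times, with $\Sigma\ge1$. Then
\[
\E\sup_{t\le T}\Big|\int_0^tF\,ds\Big|\le Cm^4N^{-3/4}\,\Sigma .
\]
\end{lemma}

\begin{proof}
We may assume that the coefficients are real. By oddness,
\[
\int F_{\mathfrak b}f\,d\nu=\frac12\int F_{\mathfrak b}(\sigma)\big(f(\sigma)-f(\sigma^{\mathfrak b})\big)\,d\nu .
\]
Factor the last bracket as a difference of squares and apply Young's inequality. This shows that, for every $q>0$, Fact \ref{FK} applies to
\[
V=\pm qF-\frac{q^2}{2D}\sum_{\mathfrak b}F_{\mathfrak b}^2 .
\]
Take the maximum of $N^{1+\beta}\int_0^tV\,ds$ over both signs and over $N^4$ equally spaced times in $[0,T]$. Its exponential has $\E_\nu$-expectation at most $2N^4$. The entropy inequality, (\ref{renyi}) and Lemma \ref{moment} give
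\[
\E\max\Big|\int_0^tF\,ds\Big|\le\frac{Cm}{qN^{1+\beta}}+Cqm^5\Sigma^2 .
\]
For the best $q$, the right side is $Cm^3N^{-(1+\beta)/2}\Sigma=Cm^{13/4}N^{-3/4}\Sigma$. Between consecutive grid points the integral changes by $O(1/N)$.
\end{proof}

\subsection{Replacement of the current}

Call a time dependent function $F$ \emph{negligible} if
\[
\E\sup_{t\le T}\Big|\int_0^tF\,ds\Big|\le Cm^4N^{-1/5}.
\]
By Lemma \ref{moment}, a polynomial of degree at most 5 with $\|F\|\le CN^{-1/4}$ at all times is negligible. So is any $F$ as in Lemma \ref{odd} with $\Sigma^2\le CN\log N$.

\subsubsection{Terms of higher degree}

\begin{lemma}\label{higher}
Let $A,A'$ be fixed monomials of degree at most 5, with translates $A_x,A'_x$. Let $c_x,c_{x,y}$ be deterministic continuous functions of time, bounded by 1. The following are negligible:
\begin{enumerate}[(a)]
\item $\sum_xc_x(A_x-A'_x)$, if $A$ and $A'$ have the same number of factors in each lane;
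\item $\sum_xc_xA_x$, if $A$ has degree at least 3;
\item $N^{-1}\sum_{x,y}c_{x,y}A_x\sigma^i_y$, if $A$ has degree 2, 3 or 4.
\end{enumerate}
\end{lemma}

\begin{proof}
Move one factor of a monomial across a bond $\mathfrak b$, to a free neighbouring site of its lane. The difference of the two monomials is odd under $\sigma\mapsto\sigma^{\mathfrak b}$. A sequence of such steps thus produces a sum as in Lemma \ref{odd}. In the sums below, any given monomial occurs a bounded number of times. Hence $\Sigma^2$ is at most a constant times the sum of the squared coefficients of the steps.

(a) A bounded number of steps leads from $A$ to $A'$. So $\Sigma^2\le CN$.

(b) Order the factors of $A$ by position, breaking ties arbitrarily. Let $\ell=\lfloor N/10\rfloor$ and choose $(z_1,z_2)$ uniformly in $\{\ell,\dots,2\ell\}^2$. Move the first factor $z_1$ steps to the left and the last factor $z_2$ steps to the right. Perform the steps along a monotone lattice path from $(0,0)$ to $(z_1,z_2)$ which stays within distance 2 of the straight segment. Then average over $(z_1,z_2)$.

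A given edge at distance $r$ from the origin is used with probability at most $C/(1+r)$. Therefore
\[
\Sigma^2\le CN\sum_{r\le4\ell}(1+r)^{-1}\le CN\log N .
\]
What remains consists of $O(N\ell^2)$ monomials with coefficients $O(\ell^{-2})$. At least one factor has not moved, so each monomial determines $(x,z_1,z_2)$ up to boundedly many choices. The squared norm of the remainder is thus $O(N/\ell^2)$.

(c) Let $\ell=\lfloor\sqrt N\rfloor$. Each product $A_x\sigma^i_y$ is a nonconstant monomial, and it determines $(x,y)$ up to boundedly many choices. So the terms with $x,y$ at distance at most $3\ell$ have total squared norm $O(\ell/N)$. In the other terms, move the last factor of $A_x$ to the right by a distance uniform in $\{1,\dots,\ell\}$. This gives $\Sigma^2\le C\ell$ and a remainder of squared norm $O(1/\ell)$.
\end{proof}

\subsubsection{Quadratic terms}

Fix $i$ and $1\le|k|\le\sqrt N$. Write
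\[
\tau=N^{1+\beta}t,\qquad\omega=2\pi k/N,\qquad e_x=e^{-\ii\omega(x-\lambda_i\tau)} .
\]

\begin{lemma}\label{quadratic}
Let $i,j,l$ be different, and let $k'$ be as in (\ref{res}). Then
\[
\frac1{|k|}\Big(\sum_xe_x\sigma^j_x\sigma^l_x-m\,u^N_j(k-k')\,u^N_l(k')\Big)
\]
is negligible, uniformly in $k$.
\end{lemma}

\begin{proof}
Put $\Delta=\lambda_l-\lambda_j$. Define an $N$-periodic function by
\[
\varphi(z)=\frac{e^{-2\pi\ii k'z/N}}{\Delta}\times
\begin{cases}1-z/N,&k'\in\Z,\\(1-e^{-2\pi\ii k'})^{-1},&k'\notin\Z,\end{cases}
\qquad0\le z<N .
\]
It is uniformly bounded, because $\Delta k'\in\Z$. It jumps by $1/\Delta$ at $z=0$. Elsewhere $\varphi'=O(|\omega|)$, $\varphi''=O(\omega^2)$, and
\begin{equation}\label{phi}
\Delta\varphi'(z)+\ii\omega(\lambda_i-\lambda_j)\varphi(z)
=-N^{-1}e^{-2\pi\ii k'z/N}\,\mathbf 1_{\{k'\in\Z\}} .
\end{equation}
Our corrector is
\[
G=\sum_{x,y}\Gamma(x,y)\,\sigma^j_x\sigma^l_y,\qquad\Gamma(x,y)=e_x\,\varphi(y-x-10).
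\]

We first show that $(\partial_\tau+L)G$ is negligible. By Dynkin's formula, its integral over $[0,t]$ is $N^{-1-\beta}(G_t-G_0-\mathcal M_t)$, with a martingale $\mathcal M$. The coefficients of $G$ depend on time only through a common phase, and $\|G\|\le CN$. So Lemma \ref{moment} bounds the boundary terms by $CmN^{-\beta}$. The change of $G$ under one exchange has norm $O(1+|k|/\sqrt N)=O(1)$. Hence $\E|\mathcal M_T|^2\le CN^{2+\beta}m^2$. By Doob's inequality the martingale contributes at most $CmN^{-\beta/2}=Cm^{5/4}N^{-1/4}$.

We now compute $(\partial_\tau+L)G$ from (\ref{Lsigma}). Since $j\ne l$, no jump changes both factors of $\sigma^j_x\sigma^l_y$, and the Leibniz rule is exact. After summation by parts, the nonlinear currents contribute
\[
\sum_{x,y}\big(\Gamma(x+1,y)-\Gamma(x,y)\big)w^j_x\sigma^l_y
+\sum_{x,y}\big(\Gamma(x,y+1)-\Gamma(x,y)\big)\sigma^j_xw^l_y .
\]
The coefficients are $O(|k|/N)$, except when $y-x\in\{9,10\}$. In those terms the two factors involve disjoint sets of spins, so all monomials have degree at least 3. By Lemma \ref{higher}(b,c), the whole expression is $|k|$ times a negligible function.

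The remaining part is $\sum_{x,y}e_x\tilde\varphi(y-x-10)\sigma^j_x\sigma^l_y$, where
\[
\tilde\varphi(z)=\ii\omega\lambda_i\varphi(z)
+\sum_ra_j(r)e^{\ii\omega r}\varphi(z+r)+\sum_ra_l(r)\varphi(z-r).
\]
At distance more than 2 from the jump, Taylor's formula shows that $\tilde\varphi$ equals the left side of (\ref{phi}), up to $O(\omega^2)$. Near the jump, $\varphi$ is a constant plus $\Delta^{-1}\mathbf 1_{\{z\ge0\}}$, up to $O(|\omega|)$. So for $|z|\le2$ we have $\tilde\varphi(z)=d_z+O(|\omega|)$, with constants $d_z$ satisfying
\[
\sum_zd_z=\Delta^{-1}\sum_rr\big(a_j(r)-a_l(r)\big)=1 .
\]
The remaining part therefore equals
\[
\sum_{|z|\le2}d_z\sum_xe_x\sigma^j_x\sigma^l_{x+10+z}
-m\,u^N_j(k-k')\,u^N_l(k'),
\]
up to a quadratic polynomial of norm $O(|k|/\sqrt N)$. This error includes the effect of dropping a factor $e^{20\pi\ii k'/N}$ in the last term. Lemma \ref{higher}(a) finishes the proof.
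\end{proof}

\subsection{The equations for the modes}\label{eqmodes}

We prove Theorem \ref{thm1}. Apply Dynkin's formula to $u^N_i(k)=N^{\beta-1}\sum_xe_x\sigma^i_x$. By (\ref{Lsigma}), its drift in the time $t$ is
\[
N^{1+\beta}\Big(\ii\omega\lambda_i+\sum_ra_i(r)e^{\ii\omega r}\Big)u^N_i(k)
+\frac{N(e^{-\ii\omega}-1)}m\sum_xe_xw^i_x .
\]
The coefficient of $u^N_i(k)$ is $O(k^2N^{\beta-1})$, and $N(e^{-\ii\omega}-1)=-2\pi\ii k+O(k^2/N)$. By (\ref{w}) and Lemmas \ref{higher} and \ref{quadratic},
\[
\sum_xe_xw^i_x-m\sum_{j<l}g_{ijl}\,u^N_j(k-k')\,u^N_l(k')
\]
is $|k|$ times a negligible function. The martingale has jumps $O(|k|N^{\beta-2})$ at total rate $O(N^{2+\beta})$. So its variance is at most $Ck^2N^{3\beta-2}\le Ck^2N^{-1/2}$. Together with Lemma \ref{moment}, these estimates give (\ref{closed}).

Set
\begin{equation}\label{tilde}
\tilde u^N_i(k,t)=u^N_i(k,0)+\int_0^tR_i(k,u^N(s))\,ds .
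\end{equation}
For fixed $k$, the Lipschitz constant of this function on $[0,T]$ has bounded expectation, by Lemma \ref{moment}. Hence $\tilde u^N$ is tight in the product of the locally uniform topologies. If $\beta>7/15$, then $m^3N^{-1/5}\to0$. So $u^N$ is tight as well, has the same limit points as $\tilde u^N$, and we can pass to the limit in (\ref{tilde}). The modes $k=0$ are conserved exactly. \qed

\subsection{The cascade}\label{cascade}

\subsubsection{Notation}

From now on we consider the four-lane model. Fix $\alpha$ and put
\[
\rho=2^{-\alpha},\qquad\gamma_n=2\pi\,2^{(1-\alpha)n},\qquad
\theta=\gamma_{n-1}/\gamma_n\in(1/2,1).
\]
The variables of \emph{level} $n\ge0$ are
\[
(X_n,Y_n,P_n,V_n)=\rho^{-n}\big(u_1(2^n),\ u_2(2^n),\ -\ii u_3(2^{n+1}),\ -\ii u_4(3\cdot2^n)\big).
\]
The profile $v^\alpha$ corresponds to $(0,0,1,1)$ at every level. With $Y_{-1}=V_{-1}=0$, the equations (\ref{four}) become
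\begin{equation}\label{shell}
\begin{aligned}
\dot X_n&=\gamma_n\big(P_n\overline Y_n+\kappa\rho^{-2}V_{n-1}\overline Y_{n-1}\big),
&\qquad\dot P_n&=-2\gamma_nX_nY_n,\\
\dot Y_n&=\gamma_n\big(P_n\overline X_n+\kappa\rho V_n\overline X_{n+1}\big),
&\dot V_n&=-3\kappa\rho\gamma_nX_{n+1}Y_n .
\end{aligned}
\end{equation}

Let $T\ge1$ and $0<\zeta\le\kappa$. A \emph{$(J,\zeta)$-solution} on $[0,T]$ consists of absolutely continuous functions $X_n,Y_n,P_n,V_n$ for $n\le J$, and $X_{J+1}$, such that:
\begin{itemize}
\item all of them are bounded by 2 in modulus;
\item the equations (\ref{shell}) with $n\le J$ hold up to additive errors of modulus at most $\zeta^2/T$;
\item at time zero, the variables of each level $n<J$ are within $\zeta$ of $(0,0,1,1)$, and $|P_J-1|\le\zeta$.
\end{itemize}
All statements of this subsection concern such a solution, and are uniform in $J$. The times that occur are assumed to be at most $T$. This will be ensured by the choice of $T$ in Lemma \ref{chain}.

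Fix $\theta<\mu<\mu'<1$ and set $\delta=(1-\mu')/102$. ``Small $\kappa$'' means small depending only on these choices and on $\alpha$. Define
\[
Z_n=X_n+\overline Y_n,\qquad W_n=X_n-\overline Y_n,\qquad M_n=|X_n|+|Y_n| .
\]
Here $Z_n$ is the unstable coordinate and $W_n$ the stable one, and $|Z_n|,|W_n|\le M_n\le|Z_n|+|W_n|$. We say that level $n$ \emph{ignites} at time $t_n$ if
\begin{equation}\label{ignite}
|Z_n(t_n)|=\delta,\qquad\gamma_nt_n\ge\tfrac15\log\tfrac1\kappa,\qquad
M_n(t)\le3\delta e^{-\mu\gamma_n(t_n-t)}\quad(0\le t\le t_n).
\end{equation}

\subsubsection{Growth within one level}

\begin{lemma}\label{growth}
Let $\kappa$ be small, $n\le J$ and $b=|Z_n(t')|$. Suppose that
\begin{gather*}
b\ge17\kappa/\delta,\qquad B\le\min\big\{10\sqrt\kappa,\ \delta(b/\delta)^{\mu/\mu'}\big\},\\
M_n(t)\le Be^{-\mu\gamma_n(t'-t)}\quad(0\le t\le t').
\end{gather*}
Then level $n$ ignites at a time $t_n\le t'+2\gamma_n^{-1}\log(1/\kappa)$.
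\end{lemma}

\begin{proof}
Drop the index $n$, and let primes on $Z,W,P$ denote derivatives in the time $\gamma_nt$. We have $2\zeta\le b\le B\le\delta$, and $B^2\le\delta b$ because $2\mu/\mu'>1$. In each of the equations for $X$ and $Y$, the coupling term and the error together are at most $17\kappa$. Therefore
\[
|Z'-Z|\le|P-1|M+2\delta b,\qquad|W'+W|\le|P-1|M+2\delta b .
\]
Apart from its error term, $|P'|\le M^2/2$. The initial deviation of $P$ and its total accumulated error are at most $2\zeta$. In particular, $|P(t')-1|\le2\zeta+B^2\le2B$.

Consider the maximal interval starting at $t'$ on which
\[
|Z|\le\delta\qquad\text{and}\qquad|P-1|M\le100\,\delta|Z| .
\]
On it $|Z|$ increases from $b$, with logarithmic derivative in $[\mu',2]$. It follows that $|W|\le B+|Z|$, that $M\le B+2|Z|$, and that
\[
|P-1|\le2B+2B^2\log(|Z|/b)+4|Z|^2\le2B+6\delta|Z| .
\]
Hence $|P-1|M\le24\delta|Z|$. So the interval ends at a time $t_n$ with $|Z(t_n)|=\delta$, and
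\[
\tfrac12\log(\delta/b)\le\gamma_n(t_n-t')\le\tfrac1{\mu'}\log(\delta/b).
\]
Since $\kappa\le b\le10\sqrt\kappa$, this gives both required bounds on $t_n$. It also gives $B\le\delta e^{-\mu\gamma_n(t_n-t')}$. The last condition in (\ref{ignite}) now follows from the hypothesis for $t\le t'$, and from $M\le B+2|Z|$ for $t\ge t'$.
\end{proof}

\subsubsection{The first pulse}

Let
\[
\psi(s)=\frac1{\sqrt2\cosh(s-s_0)},
\]
where $s_0>0$ is determined by $2\psi(0)=\delta$.

\begin{lemma}\label{pulse}
Given $S,\varepsilon>0$, the following holds for all sufficiently small $\kappa$. If level $n$ ignites at $t_n$, then there is a complex number $z$ with $|z|=1$ such that
\[
|X_n(t_n+s/\gamma_n)-z\psi(s)|\le\varepsilon\qquad\text{for }|s|\le S .
\]
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples with $\kappa\to0$. As functions of $s=\gamma_n(t-t_n)$, the variables $X_n,Y_n,P_n$ are bounded and uniformly Lipschitz. Also $\gamma_nt_n\to\infty$. So a subsequence converges locally uniformly on $(-\infty,S]$ to a solution of
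\[
X'=P\overline Y,\qquad Y'=P\overline X,\qquad P'=-2XY .
\]
By (\ref{ignite}), this solution has $|X(0)+\overline Y(0)|=\delta$, and for $s\le0$
\[
|X|+|Y|\le3\delta e^{\mu s},\qquad|P-1|\le5\delta^2e^{2\mu s}.
\]
The quantity $\operatorname{Im}(\overline PXY)$ is conserved, so it vanishes. Thus the argument of $P$ is constant for $s\le0$, and $P$ is real there. Then $W=X-\overline Y$ solves $W'=-PW$ and is bounded on the negative half-line. This forces $W=0$.

We are left with $X'=PX$ and $P'=-2|X|^2$, where $P^2+2|X|^2=1$. Hence $P=-\tanh(s-s_0)$ and $X=z\psi$ for $s\le0$. By uniqueness for the differential equations, the same holds up to $S$. This is a contradiction.
\end{proof}

\subsubsection{Passing to the next level}

\begin{lemma}\label{transfer}
There is $S\ge s_0$ such that the following holds for small $\kappa$. If level $n\ge1$ ignites at $t_n$ and $\zeta e^{\mu\gamma_nt_n}\le\kappa^2$, then level $n-1$ ignites at a time
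\[
t_{n-1}\le t_n+\big(S+2\log(1/\kappa)\big)/\gamma_{n-1}.
\]
\end{lemma}

\begin{proof}
Put $c=\frac14\int_0^1e^{-\theta s}\psi(s)\,ds$. Choose $S\ge\max\{1,s_0\}$ so large that
\begin{equation}\label{S}
\frac{3\delta e^{-(\mu-\theta)S}}{\mu-\theta}\le c,\qquad
c\rho\theta e^{\theta S}\ge\frac{17}\delta .
\end{equation}
Constants in this proof may depend on $S$, but not on $\kappa$, $n$ or $J$. Set
\[
t'=t_n+S/\gamma_n,\qquad\mathcal E(t)=e^{-\mu\gamma_n(t'-t)},\qquad U=\max_{n'<n}M_{n'} .
\]
On $[0,t']$ we have $M_n\le C\mathcal E$ and $\zeta e^{\mu\gamma_nt}\le C\kappa^2\mathcal E(t)$.

We first bound the lower levels. As long as $|P_{n'}-1|\le\kappa$ for all $n'<n$, the equations (\ref{shell}) give
\[
\dot U\le\theta\gamma_n\big((1+11\kappa)U+2\kappa M_n\big)+2\zeta^2/T .
\]
For small $\kappa$ we have $\theta(1+11\kappa)\le(\theta+\mu)/2$. So Gronwall's inequality yields
\begin{equation}\label{lower}
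U(t)\le4\zeta e^{\mu\gamma_nt}+C\kappa\mathcal E(t)\le C_1\kappa\,\mathcal E(t).
\end{equation}
Integrating the equations for $P_{n'}$ and $V_{n-1}$, we get $|P_{n'}-1|+|V_{n-1}-1|\le C\kappa^2$. For small $\kappa$ this is less than $\kappa$. Hence these bounds hold on all of $[0,t']$.

Consequently, on $[0,t']$,
\[
\dot Z_{n-1}=\gamma_{n-1}\big(Z_{n-1}+\kappa\rho X_n+O(\kappa^2\mathcal E)\big)+O(\zeta^2/T).
\]
Since $\mu>\theta$, variation of constants gives
\begin{equation}\label{kick}
Z_{n-1}(t')=\kappa\rho\theta e^{\theta S}\int_{-\gamma_nt_n}^S
e^{-\theta s}X_n(t_n+s/\gamma_n)\,ds+O(\kappa^2).
\end{equation}
By (\ref{ignite}) and (\ref{S}), the part of the integral with $s<-S$ has modulus at most $c$. By Lemma \ref{pulse} and the positivity of $\psi$, the part with $|s|\le S$ has modulus at least $3c$ for small $\kappa$. Therefore
\[
|Z_{n-1}(t')|\ge c\rho\theta e^{\theta S}\kappa\ge17\kappa/\delta .
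\]
Now apply Lemma \ref{growth} to level $n-1$, with $B=C_1\kappa$. The bound on the past follows from (\ref{lower}), because $\gamma_n\ge\gamma_{n-1}$. The condition on $B$ holds for small $\kappa$, because $\mu/\mu'<1$.
\end{proof}

\begin{lemma}\label{chain}
For small $\kappa$ there are $K<\infty$ and $\zeta_0\in(0,\kappa^2]$ with the following property. Consider a $(J,\zeta)$-solution on $[0,T]$, where $T=K+1$. Suppose that for some $t'\le1$
\begin{equation}\label{start}
\begin{gathered}
|Z_J(t')|\ge\tfrac12\sqrt\kappa,\qquad\zeta e^{\mu\gamma_Jt'}\le\zeta_0,\\
M_J(t)\le10\sqrt\kappa\,e^{-\mu\gamma_J(t'-t)}\quad(0\le t\le t').
\end{gathered}
\end{equation}
Then $\max_{t\le t'+K/\gamma_n}|X_n(t)|\ge1/2$ for every $n\le J$.
\end{lemma}

\begin{proof}
Set $K_1=(S+2\log(1/\kappa))/(1-\theta)$, $K=K_1+S$ and $\zeta_0=\kappa^2e^{-K}$. We show by downward induction that level $n$ ignites at a time $t_n\le t'+K_1/\gamma_n$. For $n=J$ this is Lemma \ref{growth} with $B=10\sqrt\kappa$. If it holds for $n\ge1$, then $\gamma_nt_n\le\gamma_Jt'+K$. So Lemma \ref{transfer} applies, and gives the claim for $n-1$. All times used are at most $T$. Finally, apply Lemma \ref{pulse} with $\varepsilon=1/10$ at $s=s_0$, where $\psi(s_0)=1/\sqrt2$.
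\end{proof}

\subsection{Ignition by thermal noise}\label{noise}

\subsubsection{Back to the particle system}

Let $T$ be as in Lemma \ref{chain}. Let $J$ depend on $N$, with $\rho^J\ge m^{-1/2}$. Then $2^J\le m^{1/(2\alpha)}$, so any fixed power of $m$ or $2^J$ is an arbitrarily small power of $N$ when $\beta$ is close to $1/2$. We choose $\beta_0$ so that the finitely many such comparisons below hold.

By (\ref{closed}), Lemma \ref{moment} and Markov's inequality, with probability tending to one we have
\begin{equation}\label{good}
\sup_{t\le T}|u^N_i(k,t)-\tilde u^N_i(k,t)|\le N^{-1/6},\qquad
\sup_{t\le T}|u^N_i(k,t)|\le N^{1/100}
\end{equation}
for all $i$ and $1\le k\le2^{J+4}$. Form the level variables from $\tilde u^N$. On the event (\ref{good}), the definition (\ref{tilde}) shows that they satisfy (\ref{shell}) for $n\le J+1$, with errors $O(N^{-1/7})$. The normalized quantities (\ref{MRinv}) are
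\begin{equation}\label{inv}
|Y_n|^2+\tfrac12|P_n|^2+\tfrac13|V_n|^2,\qquad
|X_n|^2+\tfrac12|P_n|^2+\tfrac23\rho^{-2}|V_{n-1}|^2 .
\end{equation}
For $n\le J+1$ they therefore change by $O(N^{-1/8})$ on $[0,T]$. Both errors are $o(1/m)$.

Suppose that initially $|X_n|,|Y_n|\le0.01$ and $|P_n|,|V_n|\le1.01$ for $n\le J+1$. Then (\ref{inv}) keeps all these variables bounded by 2. So, for $m^{-1/2}\le\zeta\le\kappa$, we have a $(J,\zeta)$-solution on the event (\ref{good}) as soon as its initial conditions hold.

The initial values have means $\hat v^N_i(k)+O(kN^{-\alpha})=\hat v^N_i(k)+o(m^{-1/2})$. Their fluctuations are
\begin{equation}\label{clt}
\sqrt m\,\big(u^N_i(k,0)-\E u^N_i(k,0)\big)
=N^{-1/2}\sum_x\big(\sigma^i_x(0)-\E\sigma^i_x(0)\big)e^{-2\pi\ii kx/N}.
\end{equation}
These have second moment at most 1. By Lindeberg's theorem, any fixed number of them, with distinct pairs $(i,k)$ and $1\le k\le\sqrt N$, converge to independent standard complex Gaussians. The wave numbers may depend on $N$.

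\subsubsection{The fixed profile}

Let $v^N=v^\alpha$, and let $J$ be the largest integer with $\rho^J\ge m^{-1/2}$. Take $\zeta=\zeta_0$ and $t'=0$. Let $\mathcal B_N$ be the event that $|X_J(0)-\sqrt\kappa|\le\zeta$, and that all other variables of the levels $n\le J+1$ start within $\zeta$ of their values for $v^\alpha$. On $\mathcal B_N$ the conditions (\ref{start}) hold.

We bound its probability from below. At level $J-r$, the fluctuations are those in (\ref{clt}) multiplied by a number between $\rho^{r+1}$ and $\rho^r$. Fix $r_0$. By the central limit theorem, the conditions on the levels $J-r_0,\dots,J+1$ hold with lower limiting probability at least some $2p>0$. This $p$ can be chosen independently of $r_0$, because the corresponding infinite product of Gaussian probabilities is positive. By Chebyshev's inequality, the conditions on the lower levels fail with probability at most $C\rho^{2r_0}/\zeta^2$. Choose $r_0$ so that this is at most $p$.

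Thus Lemma \ref{chain} applies with probability at least $p-o(1)$.

\subsubsection{The truncated profile}

Now let $J=J_N$ be as in part (iii). The truncation sets $V_J$ and all variables of higher levels to zero. Put
\[
\chi=\rho^{-J}m^{-1/2}=m^{-1/2}N^{o(1)},\qquad\zeta=\chi\log N .
\]
With probability tending to one, (\ref{good}) holds and all variables of the levels $n\le J+1$ start within $\zeta$ of their values for $v^N$. We work on this event. The second quantity in (\ref{inv}), at level $J+1$, then gives $|X_{J+1}|,|V_J|\le C\zeta$ on $[0,T]$.

Let $\xi$ be the vector with components $(\sqrt2/\rho)^{J-n}X_n$ and $(\sqrt2/\rho)^{J-n}\overline Y_n$, $0\le n\le J$. Write $|\cdot|$ for the Euclidean norm and the associated operator norm. In the time $s=\gamma_Jt$, the equations (\ref{shell}) become
\[
\frac{d\xi}{ds}=H(s)\xi+O(N^{o(1)}\zeta^2).
\]
The matrix $H$ is Hermitian and tridiagonal, with zero diagonal. Its entries above the diagonal are alternately $\theta^{J-n}P_n$ and $\sqrt2\kappa\theta^{J-n}\overline V_n$. Let $H_0$ be the matrix obtained by replacing $P_n$ and $V_n$ by 1. The equations for $P_n$ and $V_n$ give
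\begin{equation}\label{H}
|H(s)-H_0|\le C\Big(\zeta+\int_0^s|\xi|^2\Big).
\end{equation}

The matrix $H_0$ differs by at most $\sqrt2\kappa$ in norm from a block diagonal matrix with eigenvalues $\pm\theta^{J-n}$. So for small $\kappa$, its top eigenvalue $\Lambda$ lies in $[\mu',2]$, and all its other eigenvalues are at most $\mu$. It has a real unit top eigenvector $\mathbf e$ within $O(\kappa)$ of $(0,\dots,0,1,1)/\sqrt2$.

Put $z=\mathbf e\cdot\xi(0)$ and $b=|z|$. The real part of $z$ is a linear combination of independent symmetric spins. By orthogonality of the Fourier modes its variance is at least $\chi^2/2$, and its coefficients are at most $\chi N^{-1/2+o(1)}$. By the central limit theorem, $b\ge\chi/\log N$ with probability tending to one. Assume this. Then both $b$ and $|\xi(0)|$ are of size $\chi N^{o(1)}$.

Define $s'$ by $be^{\Lambda s'}=\sqrt\kappa$. Then $s'=O(\log N)$ and $e^{\mu s'}\le b^{-\mu/\mu'}$. Hence both $\zeta e^{\mu s'}$ and
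\[
r_N:=|\xi(0)|e^{\mu s'}
\]
are bounded by a negative power of $N$. We claim that
\begin{equation}\label{linear}
|\xi(s)-e^{sH_0}\xi(0)|\le\tfrac1{10}be^{\Lambda s}\qquad(0\le s\le s').
\end{equation}
As long as this holds,
\begin{equation}\label{xi}
|\xi(s)|\le2be^{\Lambda s}+|\xi(0)|e^{\mu s}
\le\min\big\{3\sqrt\kappa\,e^{-\mu(s'-s)},\ N^{o(1)}be^{\Lambda s}\big\}.
\end{equation}
Then (\ref{H}) gives $|H(s)-H_0|\le C(b^2e^{2\Lambda s}+\zeta+r_N^2)$. By variation of constants, the left side of (\ref{linear}), divided by $be^{\Lambda s}$, is at most
\[
C\sqrt\kappa\int_0^{s'}be^{\Lambda s}ds
+N^{o(1)}\big(\zeta+r_N^2+\zeta^2/b\big)\le C\kappa+o(1).
\]
For small $\kappa$ this is less than $1/10$, and (\ref{linear}) follows by continuity.

At time $s'$ we therefore have $|\xi-\sqrt\kappa(z/b)\mathbf e|\le\sqrt\kappa/10+r_N$. This implies $|Z_J|\ge\sqrt\kappa/2$. Together with (\ref{xi}), it proves (\ref{start}) for $t'=s'/\gamma_J$. Since $J\gg\log\log N$, we have $t'=o(1)$.

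Thus Lemma \ref{chain} applies with probability tending to one.

\subsection{Conclusion of the proof}

\emph{Parts (ii) and (iii) of Theorem \ref{thm2}.} In both cases $J\to\infty$ and $t'=o(1)$. Fix $n_0$. For $n\le n_0$ and large $N$ we have $t'+K/\gamma_n\le K2^{-(1-\alpha)n}$. By Lemma \ref{chain}, $\tilde u^N$ satisfies the conditions of $\mathcal A_K$ with $n\le n_0$, with probability at least $p-o(1)$ in case (ii) and $1-o(1)$ in case (iii). These conditions define a closed set of continuous paths. So the bounds pass to every limit point. It remains to let $n_0\to\infty$.

\emph{Part (i).} If $v$ is Lipschitz, then $|\hat v_i(k)|\le C/|k|$ for $k\ne0$. By (\ref{MRinv}), every solution with this initial value satisfies such a bound for all times. For two solutions $u,u'$, let $d(t)=\sup_{i,k}|u_i(k,t)-u'_i(k,t)|$. The equations (\ref{four}) give $d(t)\le C\int_0^td(s)\,ds$, so $d\equiv0$. Existence and convergence follow from Theorem \ref{thm1}.

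\emph{The Corollary.} The initial measure and the dynamics have the flip symmetry, and $u_1(1,s)$ is bounded by (\ref{MRinv}). So $u_1(1,s)$ has mean zero under $\Q$. It suffices to show that, on $\mathcal A_K$, the function $X_0=u_1(1,\cdot)$ does not vanish identically on $[0,t]$.

Suppose it does. The equations (\ref{shell}) then give, in this order,
\[
P_0\equiv1,\qquad Y_0\equiv0,\qquad V_0\equiv1,\qquad X_1\equiv0\qquad\text{on }[0,t].
\]
Repeating the argument, we find that every $X_n$ vanishes on $[0,t]$. For large $n$ this contradicts the definition of $\mathcal A_K$. \qed

\end{document}
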